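\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsthm}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{remark}[thm]{Remark}

\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\eps{\varepsilon}
\newcommand\cube{\{-1,1\}^n}
\newcommand\F{\mathcal{F}}
\newcommand\yes{{\sf yes}}
\newcommand\no{{\sf no}}
\newcommand\TV{d_{\rm TV}}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{A Nearly Linear Adaptive Lower Bound for Testing Intersecting Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that testing whether a family of subsets of $[n]$ is intersecting or $\eps$-far from
intersecting takes $\Omega(n/\log^4 n)$ queries for every fixed $\eps<1/4$, even for adaptive testers
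with two-sided error. For every fixed $\eps>1/4$, a constant number of queries is enough. The same
construction shows that testing monotonicity of a Boolean function, an $\alpha$ fraction of whose
values are erased, takes $\Omega(\alpha^2 n/\log^4 n)$ adaptive queries for every fixed $\eps<1/2$.

Both problems were known to be harder than monotonicity testing for non-adaptive algorithms, by
[Chen, De, Li, Nadimpalli, Servedio, arXiv:2311.11119] and by [Pallavoor, Raskhodnikova, Waingarten].
Since monotonicity can be tested with $\tilde O(\sqrt n)$ queries, our bounds show that they are
polynomially harder for unrestricted algorithms as well.
\end{abstract}

\section{Introduction}
Identify a point $x\in\cube$ with the set $\{i \mid x_i=1\}$. The coordinatewise order $x\leq y$ is
then containment, $-x$ is the complement of $x$, and $x,y$ are disjoint exactly when $x\leq -y$. A
family $\F\subseteq\cube$ is called intersecting if no two of its members, equal or not, are disjoint.
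Its distance from being intersecting is
\[
\eps(\F)=\min_{\mathcal{G}\text{ intersecting}}\frac{|\F\triangle\mathcal{G}|}{2^n}.
\]
An $\eps$-tester is a randomized algorithm that makes membership queries to $\F$, accepts with
probability at least $2/3$ if $\F$ is intersecting, and rejects with probability at least $2/3$ if
$\eps(\F)\geq\eps$. It is non-adaptive if it fixes all of its queries before seeing any answer. Unless
stated otherwise, testers may be adaptive and may err on both sides.

The natural benchmark for this problem is testing monotonicity of $f\colon\cube\to\{0,1\}$, where a
violation is likewise a pair of points. Monotonicity can be tested with $O(n/\eps)$
queries~\cite{GGLRS} and with $\tilde O(\sqrt n/\eps^2)$ queries~\cite{KMS}. After the adaptive lower
bounds of~\cite{BB,CWX}, the work~\cite{CCCPS} showed that the exponent $1/2$ cannot be improved.
These lower bounds carry over to intersecting families: on the ground set $[n]\cup\{a,b\}$, take the
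sets $x\cup\{a\}$ with $f(x)=1$ and the sets $([n]\setminus y)\cup\{b\}$ with $f(y)=0$, so that
disjoint pairs correspond to violations of monotonicity.

The testing problem for intersecting families was introduced in~\cite{CDLNS} (see~\cite{HP} for
uniform families). That work gave a tester making $2^{\tilde O(\sqrt n)}$ queries for constant $\eps$,
and proved the following separation from monotonicity.
\begin{thm}[\cite{CDLNS}]\label{thm:CDLNS}
There is an absolute constant $\eps>0$ such that every non-adaptive $\eps$-tester for intersecting
families makes $2^{\Omega(n^{1/4})}$ queries.
\end{thm}
A similar picture holds for the erasure-resilient model of~\cite{DRTV}. Here the input is a function
$f\colon\cube\to\{0,1,\bot\}$ that equals $\bot$ on at most an $\alpha$ fraction of the points. An
$\alpha$-erasure-resilient $\eps$-tester for monotonicity must accept if the erased values can be
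filled in to give a monotone function, and must reject if every way of filling them in gives a function
that disagrees with each monotone function on at least $\eps 2^n$ points, again with probability $2/3$.
An exponential lower bound for non-adaptive testers was proved in~\cite{PRW}.

Both separations rely on hiding a set of relevant coordinates from an algorithm that cannot react to
what it sees. For adaptive testers, to the best of our knowledge, no lower bound beyond $\sqrt n$ was
known for either problem at constant $\eps$. This leaves open whether the two problems are any harder
than monotonicity once adaptivity is allowed. We show that they are.

The main step is a statement about linear functions observed through bounded noise. For
$\ell\colon\cube\to\mathbb{R}$, call a pair $(x,y)$ a \emph{$\delta$-reversal} of $\ell$ if $x\leq y$,
$\ell(x)\geq\delta$ and $\ell(y)\leq-\delta$.

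\begin{lemma}\label{lem:main}
For every $0<\delta\leq 1/20$ there is $c>0$ such that the following holds for all large enough $n$ and
all $0<\tau\leq\delta/3$. There are distributions $\mathcal{D}_{\yes}$ and $\mathcal{D}_{\no}$ over
pairs of functions $\ell,g\colon\cube\to\mathbb{R}$, in which $\ell$ is a homogeneous linear function
and $|g(x)-\ell(x)|\leq\tau$ for all $x$, with the following properties:
\begin{enumerate}
\item Under $\mathcal{D}_{\yes}$, all coefficients of $\ell$ are non-negative.
\item Under $\mathcal{D}_{\no}$, with probability at least $0.98$ there is a regular bipartite graph of
degree at least $2^{c\sqrt n}$, with sides $L,R\subseteq\cube$ of size at least $(\frac12-2\delta)2^n$,
in which every edge $(x,y)\in L\times R$ is a $\delta$-reversal of $\ell$.
\item Under each distribution, with probability at least $0.99$ the fraction of points $x$ with
$|\ell(x)|\leq 2\tau$ is at most $3\tau+\frac{1}{c\sqrt n}$.
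\item For any randomized algorithm making at most $c\tau^2n/\log^4 n$ adaptive queries to $g$, the
acceptance probabilities under $\mathcal{D}_{\yes}$ and $\mathcal{D}_{\no}$ differ by at most $0.01$.
\end{enumerate}
\end{lemma}

Thresholding $g$ in two different ways gives our two results.

\begin{thm}\label{thm:intersecting}
For every $\gamma>0$ there is $c>0$ such that for all large enough $n$ and all
$2^{-c\sqrt n}\leq\eps\leq\frac14-\gamma$, every $\eps$-tester for intersecting families makes at least
$cn/(\eps\log^4 n)$ queries. On the other hand, if $\eps\geq\frac14+\gamma$ and $n\geq 1/\gamma^2$,
then $O(1/\gamma^2)$ queries suffice.
\end{thm}

\begin{thm}\label{thm:erasure}
For every $\gamma>0$ there is $c>0$ such that for all large enough $n$, all $0<\eps\leq\frac12-\gamma$
and all $0<\alpha<1$, every $\alpha$-erasure-resilient $\eps$-tester for monotonicity of Boolean
functions makes at least $c\alpha^2n/\log^4 n$ queries.
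\end{thm}

The idea of comparing halfspaces with non-negative random weights to halfspaces with some negative
weights, where the two weight distributions share many moments, is due to~\cite{CST,CDST}. They used it
against non-adaptive monotonicity testers. As shown in~\cite{BB}, adaptive testers handle such
instances easily, by using binary search to reach the boundary of the halfspace. We exploit the fact
that deleting sets from an intersecting family, or erasing values of a monotone function, never creates
a violation. This allows us to blur the boundary with independent noise. Each query then says very
little about any one weight, however it is chosen; a similar accounting underlies lower bounds for
adaptive sensing~\cite{ACD}. We also need weight distributions that share $\Theta(\log n)$ moments
while the negative weights carry nearly all of the variance in one of them. We build these by
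interpolating at scaled squares, with a product estimate familiar from the dual polynomial for
OR~\cite{Spalek}.

\begin{remark}
Both ranges of $\eps$ are the best possible: for Theorem~\ref{thm:intersecting} this is part of the
statement, and no Boolean function has distance more than $1/2$ from monotone. For constant $\eps$,
Theorem~\ref{thm:erasure} exceeds the bound of~\cite{KMS} once $\alpha\geq n^{-1/4+\Omega(1)}$.
We do not determine the adaptive query complexity of either problem, and it remains open whether
${\rm poly}(n)$ queries suffice. A superlinear bound at constant $\eps$ would need different instances,
since $O(n)$ queries to our function $g$ estimate any one weight to constant accuracy.
\end{remark}

\section{Preliminaries}
We write $\log$ for the logarithm in base $2$, $\TV$ for total variation distance, and
$\mu(\F)=|\F|/2^n$.

\subsection{Disjoint Pairs, Matchings and Distance from Intersecting}
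To make $\F$ intersecting, one must delete at least one member of each disjoint pair in $\F$. Hence a
matching of $t$ such pairs shows that $\eps(\F)\geq t/2^n$. In the other direction we have the following
bound.

\begin{fact}\label{fact:star}
Every family $\F\subseteq\cube$ satisfies $\eps(\F)\leq\frac{\mu(\F)}{2}+\frac{1}{2\sqrt n}$.
\end{fact}
\begin{proof}
Deleting all members that miss a fixed element $i$ leaves an intersecting family. Averaged over $i$,
the measure of the deleted part is
\[
\E_x\left[1_{\F}(x)\left(\frac12-\frac{1}{2n}\sum_i x_i\right)\right]
\leq\frac{\mu(\F)}{2}+\frac{1}{2n}\E_x\Big|\sum_i x_i\Big|
\leq\frac{\mu(\F)}{2}+\frac{1}{2\sqrt n}.\qedhere
\]
\end{proof}

To handle small $\eps$, we will need matchings that survive random deletions.

\begin{fact}\label{fact:subsample}
Let $0<p\leq 1$, and let $G$ be a simple graph on $2^n$ vertices with $m$ edges and maximum degree at
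most $1/(4p)$. Keep each vertex independently with probability $p$. With probability at least
$1-\exp(-p^4m^2/2^{n+3})$, the kept vertices span a matching of size at least $p^2m/4$.
\end{fact}
\begin{proof}
Call an edge isolated if both of its endpoints are kept and none of their other neighbors is. There are
at most $1/(2p)$ such neighbors, so each edge is isolated with probability at least $p^2/2$. Isolated
edges form a matching, and so the expected size of a maximum matching is at least $p^2m/2$. This size
changes by at most $1$ when a single vertex is added or removed, and McDiarmid's inequality gives the
claim.
\end{proof}

We will also use two standard facts. A $D$-regular bipartite graph is a union of $D$ edge-disjoint
perfect matchings. A sum of $m\geq1$ independent uniform signs takes values spaced $2$ apart, each with
probability at most $1/\sqrt m$, so for every interval $I$ of length $2u$,
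\begin{equation}\label{eq:anticoncentration}
\Pr[x_1+\dots+x_m\in I]\leq\frac{u+1}{\sqrt m}.
\end{equation}

\subsection{The Weight Distributions}
\begin{lemma}\label{lem:weights}
For every $0<\eta\leq1/10$ and integer $k\geq1$, there are finitely supported distributions
$\nu_{\yes}$ on $[0,k^2/\eta]$ and $\nu_{\no}$ on $\{-1\}\cup[0,k^2/\eta]$, and a number
$\beta\geq\eta/6$, such that:
\begin{enumerate}
\item The first $k$ moments of $\nu_{\yes}$ and $\nu_{\no}$ are equal.
\item $\nu_{\no}(-1)=\beta$ and $\nu_{\yes}(1)\geq\beta$.
\item $\E_{w\sim\nu_{\no}}[w^2 1_{w\neq-1}]\leq25\eta\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $b_j=j^2/\eta$ and $T=\{0,\eta,1\}\cup\{b_1,\ldots,b_k\}$. By Lagrange interpolation, every
polynomial $h$ of degree at most $k$ satisfies
\begin{equation}\label{eq:lagrange}
h(-1)=\sum_{t\in T}a_t h(t),\qquad\text{where}\qquad
a_t=\prod_{s\in T\setminus\{t\}}\frac{1+s}{s-t}.
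\end{equation}
Taking $h=1$ shows that $\sum_{a_t>0}a_t=1+\sum_{a_t<0}|a_t|$, and we denote this number by $1/\beta$.
Let $\nu_{\yes}$ give mass $\beta a_t$ to each $t$ with $a_t>0$. Let $\nu_{\no}$ give mass $\beta$ to
$-1$ and mass $\beta|a_t|$ to each $t$ with $a_t<0$. These are probability distributions, and the first
item is a restatement of~\eqref{eq:lagrange}.

We now estimate the coefficients. As $b_j\geq10$ and $\sum_j1/b_j\leq\eta\pi^2/6$, we have
\begin{equation}\label{eq:product}
\prod_{j=1}^k\frac{b_j+1}{b_j-1}\leq\exp\Big(3\sum_{j=1}^k\frac{1}{b_j}\Big)\leq2.
\end{equation}
The coefficient $a_0$ is positive. Also
$a_1=\frac{1+\eta}{1-\eta}\prod_j\frac{b_j+1}{b_j-1}\geq1$, which gives the second item.
By~\eqref{eq:product},
\[
|a_\eta|=\frac1\eta\cdot\frac{2}{1-\eta}\cdot\prod_{j=1}^k\frac{b_j+1}{b_j-\eta}\leq\frac5\eta.
\]
For the large nodes we use the identity
\[
\prod_{i\in[k]\setminus\{j\}}\frac{i^2}{|i^2-j^2|}
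=\frac{(k!)^2}{j^2}\cdot\frac{1}{(j-1)!\,(k-j)!}\cdot\frac{2j\cdot j!}{(k+j)!}
=\frac{2(k!)^2}{(k-j)!\,(k+j)!}\leq2.
\]
Together with~\eqref{eq:product}, it gives
\[
|a_{b_j}|=\frac{2(1+\eta)}{b_j(b_j-\eta)(b_j-1)}
\prod_{i\neq j}\Big(1+\frac{1}{b_i}\Big)\prod_{i\neq j}\frac{i^2}{|i^2-j^2|}
\leq\frac{3}{b_j^3}\cdot2\cdot2=\frac{12}{b_j^3}.
\]
Since $a_0$ and $a_1$ are positive, we conclude that
\[
\frac1\beta\leq1+\frac5\eta+\sum_{j=1}^k\frac{12}{b_j^3}\leq\frac6\eta
\qquad\text{and}\qquad
\sum_{a_t<0}|a_t|t^2\leq5\eta+\sum_{j=1}^k\frac{12}{b_j}\leq25\eta.
\]
These are the bound on $\beta$ and the third item.
\end{proof}

\subsection{Gaussian Smoothing}
Distributions with many common moments are hard to tell apart after Gaussian noise is added. This is
well known (see for instance~\cite{CaiLow}), and we include the short proof of the version we need.

\begin{fact}\label{fact:hermite}
Let $U,U'$ be random variables with the same first $k$ moments and absolute value at most
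$\sqrt{k/(4e)}$, and let $G$ be a standard Gaussian independent of them. Then
$\TV(U+G,U'+G)\leq2^{-k}$.
\end{fact}
\begin{proof}
The density of $u+G$ with respect to the law of $G$ is $e^{uy-u^2/2}=\sum_{j\geq0}u^jH_j(y)/j!$, where
$H_j$ is the Hermite polynomial with $\E[H_j(G)^2]=j!$. Using $\E|H_j(G)|\leq\sqrt{j!}$ and
$j!\geq(j/e)^j$, we get
\[
\TV(U+G,U'+G)\leq\frac12\sum_{j>k}\frac{|\E[U^j]-\E[U'^j]|}{\sqrt{j!}}
\leq\sum_{j>k}\left(\frac{k/(4e)}{j/e}\right)^{j/2}\leq\sum_{j>k}2^{-j}=2^{-k}.\qedhere
\]
\end{proof}

\section{Proofs}
\subsection{Proof of Lemma~\ref{lem:main}}
Set $\eta=\delta^3/2500$ and $k=\lceil2\log n\rceil$, and take $\nu_{\yes},\nu_{\no}$ and $\beta$ from
Lemma~\ref{lem:weights}. Note that $\beta\geq\eta/6$ is bounded below in terms of $\delta$ alone. All
$o(1)$ terms below tend to $0$ with $n$ at a rate depending only on $\delta$, and $c>0$ is taken small
enough in terms of $\delta$.

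To sample from $\mathcal{D}_{\yes}$, draw $w_1,\ldots,w_n$ independently from $\nu_{\yes}$. For
$\mathcal{D}_{\no}$, draw them from $\nu_{\no}$ instead. In both cases, draw an independent centered
Gaussian $\xi(x)$ of variance $\sigma^2=\tau^2/(4\ln n)$ for each $x\in\cube$, and define
\[
\ell(x)=\frac{1}{\sqrt{\beta n}}\sum_{i=1}^nw_ix_i,\qquad
g(x)=\ell(x)+\max\big(-\tau,\min(\tau,\xi(x))\big).
\]
Then $|g-\ell|\leq\tau$ everywhere, and the first item holds because $\nu_{\yes}$ is supported on
non-negative numbers.

We next prove the second item. Let $N=\{i\mid w_i=-1\}$ and $m=|N|$. By Chernoff's bound,
$m\geq\beta n/2$ with probability $1-o(1)$. By Lemma~\ref{lem:weights} and Markov's inequality,
$\sum_{i\notin N}w_i^2\leq2500\eta\beta n=\delta^3\beta n$ with probability at least $0.99$. Fix $w$ for
which both events occur, and write
\[
\ell(x)=-\frac{S(x)}{\sqrt{\beta n}}+P(x),\qquad\text{where}\quad
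S(x)=\sum_{i\in N}x_i,\quad P(x)=\frac{1}{\sqrt{\beta n}}\sum_{i\notin N}w_ix_i.
\]
Let $J=[2\delta\sqrt{\beta n},\,m/3]$, and define
\[
L=\{x\mid -S(x)\in J,\ |P(x)|\leq\delta\},\qquad R=\{y\mid S(y)\in J,\ |P(y)|\leq\delta\}.
\]
We have $\ell\geq\delta$ on $L$ and $\ell\leq-\delta$ on $R$. For uniform $x$, the variables $S(x)$ and
$P(x)$ are independent and symmetric. The variance of $P(x)$ is at most $\delta^3$, so
$|P(x)|\leq\delta$ with probability at least $1-\delta$. By~\eqref{eq:anticoncentration} and Chebyshev's
inequality,
\[
\Pr_x\big[|S(x)|\notin J\big]\leq\frac{2\delta\sqrt{\beta n}+1}{\sqrt m}+\frac9m
\leq2\sqrt2\,\delta+o(1)\leq3\delta.
\]
Thus $\mu(L)=\mu(R)\geq\frac12(1-3\delta)(1-\delta)\geq\frac12-2\delta$.

Join $x\in L$ to $y\in R$ if $x\leq y$, $S(y)=-S(x)$, and $x,y$ agree outside $N$. Every edge is a
$\delta$-reversal. This graph is a disjoint union of pieces, one for each value $s=S(y)\in J$ and each
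admissible assignment outside $N$. In such a piece, $y$ is obtained from $x$ by raising $s$ of the
$(m+s)/2$ coordinates of $N$ on which $x$ equals $-1$, and symmetrically for $x$. The piece is
therefore regular of degree $\binom{(m+s)/2}{s}$. As $s\leq m/3$, we have $(m+s)/2\geq2s$, so this
degree is at least $2^s\geq2^{c\sqrt n}$. Keeping $\lceil2^{c\sqrt n}\rceil$ edge-disjoint perfect
matchings in each piece gives the required graph.

For the third item, note that under each distribution, with probability $1-o(1)$ at least $\beta n/2$ of
the weights have absolute value $1$. Fix $x$ on all other coordinates. The event $|\ell(x)|\leq2\tau$
then asks a sum of at least $\beta n/2$ uniform signs to lie in an interval of length
$4\tau\sqrt{\beta n}$. By~\eqref{eq:anticoncentration}, its probability is at most
$2\sqrt2\,\tau+\sqrt{2/(\beta n)}\leq3\tau+\frac{1}{c\sqrt n}$.

It remains to prove the fourth item. By fixing its randomness, we may assume that the algorithm is
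deterministic, and that it queries exactly $q$ distinct points, where $q\geq 1$. For small enough $c$,
the assumption on the number of queries implies
\begin{equation}\label{eq:budget}
q\leq\frac{\tau^2\eta^3n}{300k^4}\leq n.
\end{equation}
First we remove the truncation, replacing $g$ by $\tilde g=\ell+\xi$. When the algorithm runs on
$\tilde g$, the noise at each new query is independent of the past, and it exceeds $\tau$ in absolute
value with probability at most $2e^{-\tau^2/(2\sigma^2)}=2/n^2$. So under each distribution, the runs on
$g$ and on $\tilde g$ coincide except with probability $2/n$.

We now change the distribution of the weights from $\nu_{\yes}$ to $\nu_{\no}$ one coordinate at a time.
Consider the step that changes coordinate $i$, and condition on the values of $w_j$ for all $j\neq i$.
Let $x^1,\ldots,x^q$ be the queries to $\tilde g$, and define
\[
Y_t=x^t_i\Big(\tilde g(x^t)-\frac{1}{\sqrt{\beta n}}\sum_{j\neq i}w_jx^t_j\Big)
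=\frac{w_i}{\sqrt{\beta n}}+x^t_i\,\xi(x^t).
\]
By induction on $t$, the values $Y_1,\ldots,Y_{t-1}$ determine the first $t-1$ answers and hence the
query $x^t$. The output of the algorithm is therefore a function of $Y_1,\ldots,Y_q$ that does not
depend on $w_i$. Conditioned on $w_i$ and on $Y_1,\ldots,Y_{t-1}$, the sign $x^t_i$ is fixed and
$\xi(x^t)$ is a fresh centered Gaussian. It follows that, given $w_i$, the variables $Y_1,\ldots,Y_q$
are independent Gaussians with mean $w_i/\sqrt{\beta n}$ and variance $\sigma^2$, whichever points the
algorithm chooses.

The deviations of $Y_1,\ldots,Y_q$ from their average are independent of that average and of $w_i$.
Hence the acceptance probability changes in this step by at most the total variation distance between
the two laws of
\[
\frac{Y_1+\dots+Y_q}{\sigma\sqrt q}=\lambda w_i+G,\qquad\text{where}\quad
\lambda=\frac{\sqrt q}{\sigma\sqrt{\beta n}}
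\]
and $G$ is a standard Gaussian independent of $w_i$. Using $|w_i|\leq k^2/\eta$, $\ln n\leq k$,
$\beta\geq\eta/6$ and~\eqref{eq:budget}, we get
\[
(\lambda w_i)^2\leq\frac{4q\ln n}{\tau^2\beta n}\cdot\frac{k^4}{\eta^2}
\leq\frac{24qk^5}{\tau^2\eta^3n}\leq\frac{24k}{300}\leq\frac{k}{4e}.
\]
The two laws of $\lambda w_i$ have the same first $k$ moments, so by Fact~\ref{fact:hermite} this
distance is at most $2^{-k}\leq1/n^2$. Summing over the $n$ steps and restoring the truncation, the
acceptance probabilities under $\mathcal{D}_{\yes}$ and $\mathcal{D}_{\no}$ differ by at most
$1/n+4/n\leq0.01$.\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm:intersecting}}
We begin with the upper bound. An intersecting family contains at most one of $x$ and $-x$ for each $x$,
so its measure is at most $1/2$. If $\eps(\F)\geq\frac14+\gamma$ and $n\geq1/\gamma^2$, then
Fact~\ref{fact:star} gives $\mu(\F)\geq\frac12+2\gamma-\frac{1}{\sqrt n}\geq\frac12+\gamma$. Estimating
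$\mu(\F)$ from $O(1/\gamma^2)$ uniform samples separates the two cases.

For the lower bound, apply Lemma~\ref{lem:main} with $\delta=\min(\gamma,1/20)$ and $\tau=\delta/3$. Let
$c_0$ be the constant it provides, set $q=c_0\tau^2n/\log^4n$, and assume that
$\eps\geq2^{-c_0\sqrt n}$. Let $p=400\eps$ if $\eps\leq1/3200$, and $p=1$ otherwise. Let
$Z\subseteq\cube$ contain each point independently with probability $p$, independently of $(\ell,g)$,
and define
\[
\F=\{x\in Z\mid g(x)>\tau\}.
\]

Under $\mathcal{D}_{\yes}$ the family $\F$ is intersecting. Indeed, all of its members satisfy
$\ell>0$. If $x,x'\in\F$ were disjoint, then $x\leq-x'$, and since the coefficients of $\ell$ are
non-negative we would have $\ell(x)\leq\ell(-x')=-\ell(x')<0$.

Next we show that under $\mathcal{D}_{\no}$ we have $\eps(\F)\geq\eps$ with probability at least $0.97$.
Suppose that the graph in the second item of Lemma~\ref{lem:main} exists. For each of its edges $(x,y)$,
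the sets $x$ and $-y$ are disjoint, and $\ell$ is at least $\delta$ on both. Thus $g\geq\delta-\tau>\tau$
on both, and each of them lies in $\F$ as soon as it lies in $Z$.

If $p=1$, take a perfect matching $M\colon L\to R$ of this graph. For every $x\in L$, an intersecting
family must omit $x$ or $-M(x)$, and one omitted point accounts for at most two choices of $x$. Hence
$\eps(\F)\geq\mu(L)/2\geq\frac14-\delta\geq\eps$.

If $p=400\eps\leq1/8$, let $s=\lfloor1/(8p)\rfloor$, so that $1/(16p)\leq s\leq2^{c_0\sqrt n}$. Take $s$
edge-disjoint perfect matchings of the graph, and let $G$ be the simple graph on $\cube$ that joins $x$
to $-y$ for each of their edges $(x,y)$ with $x\neq-y$. At most one edge has $x=-y$, since this forces
$x$ to be the empty set, and each edge of $G$ arises at most twice. As $|L|\geq0.4\cdot2^n$, the number
of edges of $G$ is at least $(s|L|-1)/2\geq2^n/(100p)$. Its maximum degree is at most $2s\leq1/(4p)$. By
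Fact~\ref{fact:subsample}, except with probability $\exp(-p^22^n/80000)=o(1)$, the set $Z$ spans a
matching of $G$ of size at least $p2^n/400=\eps2^n$. This is a matching of disjoint pairs in $\F$, so
$\eps(\F)\geq\eps$.

Now suppose that some $\eps$-tester makes $Q\leq q/(100p)$ queries, which we may assume to be distinct.
It accepts $\F$ with probability at least $2/3$ under $\mathcal{D}_{\yes}$, and with probability at most
$1/3+0.03$ under $\mathcal{D}_{\no}$. Given access to $g$, we simulate it by sampling $Z$ ourselves and
querying $g(x)$ only when the tester asks for a point $x\in Z$. We stop and reject if this would take
more than $q$ queries to $g$. Each new query of the tester lies in $Z$ with probability $p$,
independently of the earlier answers, so by Markov's inequality we stop with probability at most
$pQ/q\leq0.01$. The acceptance probabilities of the simulation under the two distributions thus differ
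by at least $1/3-0.04>0.01$, contradicting the fourth item of Lemma~\ref{lem:main}. Since
$p\leq3200\eps$, every $\eps$-tester makes more than $q/(320000\eps)$ queries, and the theorem follows
for small enough $c$.\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{thm:erasure}}
Apply Lemma~\ref{lem:main} with $\delta=\min(\gamma/2,1/20)$ and $\tau=\alpha\delta/3$, and let $c_0$ be
the constant it provides. If $\alpha<2/(c_0\sqrt n)$, the claimed bound is less than $1$ for large $n$.
It then holds because a tester needs at least one query to tell a constant function from the function
$1_{x_1=-1}$, which is $1/2$-far from monotone. We therefore assume that $\alpha\geq2/(c_0\sqrt n)$, and
define
\[
f(x)=\begin{cases}
1&\text{if }g(x)>\tau,\\
0&\text{if }g(x)<-\tau,\\
\bot&\text{otherwise.}
\end{cases}
\]
If $f(x)=\bot$ then $|\ell(x)|\leq2\tau$. By the third item of Lemma~\ref{lem:main}, under each
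distribution, with probability at least $0.99$ the erased fraction is at most
$\alpha\delta+\frac{1}{c_0\sqrt n}\leq\alpha$.

Under $\mathcal{D}_{\yes}$, the function $1_{\ell>0}$ is monotone and agrees with $f$ on every point
that is not erased. Under $\mathcal{D}_{\no}$, with probability at least $0.98$ the graph in the second
item exists, and it has a perfect matching of size at least $(\frac12-2\delta)2^n\geq\eps2^n$. Each
matched pair $x\leq y$ has $g(x)\geq\delta-\tau>\tau$ and $g(y)\leq-\delta+\tau<-\tau$, so $f(x)=1$ and
$f(y)=0$. Every monotone function disagrees with $f$ on a point of each pair, and none of these points
is erased.

It follows that an $\alpha$-erasure-resilient $\eps$-tester accepts $f$ with probability at least
$2/3-0.01$ under $\mathcal{D}_{\yes}$, and with probability at most $1/3+0.03$ under
$\mathcal{D}_{\no}$. A query to $f$ is answered by one query to $g$. By the fourth item of
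Lemma~\ref{lem:main}, the tester makes more than
$c_0\tau^2n/\log^4n=\frac{c_0\delta^2}{9}\cdot\alpha^2n/\log^4n$ queries.\hfill\qedsymbol

\end{document}
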